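\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,amscd}
\usepackage[margin=27mm]{geometry}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}\newcommand{\TT}{\mathbb{T}}\newcommand{\kk}{\mathbf{k}}
\newcommand{\oo}{\mathfrak{o}}\newcommand{\g}{\mathfrak{g}}\newcommand{\q}{\mathfrak{q}}
\newcommand{\HH}{\mathfrak{H}}\newcommand{\Sc}{\mathcal{S}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\tr}{\mathrm{tr}}
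\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\an}{\mathrm{an}}\newcommand{\sn}{\mathrm{sn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Theta correspondence of torsion classes]{Theta correspondence of torsion classes and Galois representations for hyperbolic manifolds of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a closed congruence hyperbolic manifold of simplest type and of odd dimension $n\geq5$, and let $p$ be a prime not dividing the level. We prove a non-vanishing theorem for the theta lifting from $H^1(X,\overline{\mathbb F}_p)$ to the coherent cohomology of a Hilbert--Siegel variety. We deduce that every Hecke eigensystem in $H^1(X,\overline{\mathbb F}_p)$ has an associated Galois representation, whether or not it lifts to characteristic $0$.
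\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A theta correspondence raises two questions: whether a given lift is nonzero, and what its Langlands parameter is. Over $p$-adic fields, Atobe and Gan \cite{AG} answered both for tempered representations, and Baki\'c and Hanzer \cite{BH} did so in general. Globally, such answers give functorial transfers, and through these one attaches Galois representations to automorphic forms on groups without a Shimura variety, as in \cite{HST}.

Langlands reciprocity is also expected for mod $p$ cohomology classes \cite{Ash}. These need not come from automorphic forms, so they cannot be integrated against a theta kernel. This paper treats the theta correspondence for such classes on hyperbolic manifolds.

Let $F\neq\Q$ be a totally real field. Let $V$ be a quadratic space over $F$ of even dimension $m\geq6$, of signature $(m-1,1)$ at one real place and positive definite at the others. The locally symmetric spaces $X_K$ of $\SO(V)$ are closed hyperbolic manifolds of dimension $n=m-1$. Assume that $F$, $V$ and $K$ are unramified outside a multiple $N$ of $6$. Let $p\nmid N$, and let $\lambda$ be a Hecke eigensystem in $H^1(X_K,\overline{\mathbb F}_p)$. The two questions now read as follows.

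\medskip\noindent{\bf Problem A:} Find a symplectic group to which $\lambda$ has a nonzero theta lift.

\medskip\noindent{\bf Problem B:} Determine the lift, and construct from it the global parameter of $\lambda$.
\medskip

Our answer to Problem A is Theorem \ref{main}. Unless $\lambda$ comes from a character, a quadratic twist of $\lambda$ lifts to the coherent cohomology, in degree at most $1$ and weight $m/2$, of the Hilbert--Siegel variety of $\Sp_{2n}$. The Satake parameters of the lift are given by the same rule as in \cite[Theorem 4.3]{AG}. This leads to an answer to Problem B.

\begin{thm}\label{galois}
For every Hecke eigensystem $\lambda$ in $H^1(X_K,\overline{\mathbb F}_p)$ there is a continuous semisimple representation
\[
\rho_\lambda\colon\Gal(\overline F/F)\to\GL_m(\overline{\mathbb F}_p)
\]
such that, for every finite place $w\nmid pN$, $\rho_\lambda$ is unramified at $w$ and $\rho_\lambda(\Frob_w)$ has the same characteristic polynomial as the Satake parameter of $\lambda$ at $w$.
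\end{thm}

In particular the theorem applies to the $p$-torsion of $H_1(X_K,\Z)$. Its scope is limited to degree $1$, to odd $n$, and to levels prime to $p$. I do not obtain reciprocity in the middle degrees. Nor do I show that $\rho_\lambda$ has the reducible shape that it has for classes of characteristic $0$. Like the main theorem of \cite{Sch}, Theorem \ref{galois} depends on Arthur's classification for symplectic groups. Theorem \ref{main} does not.

We recall the earlier work. The first Betti number of $X_K$ is positive for small $K$ \cite{Mi}, and Bergeron--Millson--M\oe glin \cite{BMM} showed that $H^1(X_K,\mathbb C)$ is spanned by theta lifts. Their method does not see torsion. Scholze \cite{Sch} proved reciprocity for torsion classes of general linear groups over totally real and CM fields, using the boundary of Shimura varieties. I know of no such realization of $X_K$. Kudla and Millson \cite{KM} constructed theta lifts of real cohomology classes. Kallal and Venkatesh \cite{KV} have announced an algebraic version with torsion coefficients, based on the higher cohomology of non-ample line bundles on abelian varieties; see also \cite{Ka} and the earlier \cite{Po}. The idea of our theta class is theirs. I have seen only the announcement of \cite{KV}, so Section \ref{theta} proves everything we need about this class.

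The new part of this paper is the non-vanishing. Modulo $p$, the $L$-value in the Rallis inner product formula could vanish, and classes in higher coherent cohomology are not determined by Fourier coefficients. We argue instead in three steps.
\begin{itemize}
\item After translation at one place, an eigenclass $c$ is nonzero on a closed geodesic given by a unit $\ep$ of a quadratic extension $E/F$. This is a mod $p$ Lefschetz property in the spirit of \cite{RV}.
\item The theta lift of $c$ is a torsor under a sheaf of modular forms. If the lifted eigensystem did not occur, this torsor would have a canonical section. A Fourier--Jacobi coefficient of the section yields a dihedral Hilbert modular form of weight one, on which $\ep$ acts nontrivially and unipotently at one auxiliary prime.
\item This contradicts Artin reciprocity for $E$.
\end{itemize}
The last step was suggested by the role of units in the deformation of weight one forms \cite{DLR,HV}.

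Section 2 fixes notation, and Section 3 states the main theorem. Sections 4, 5 and 6 treat theta classes, geodesics and weight one forms, independently of each other. The proofs are completed in Section 7. Appendix A collects the results on Hecke algebras that we quote.

\section{Notation}
\subsection{Fields}
Let $F\neq\Q$ be totally real, with a distinguished real place $\infty_1$, and let $p\geq5$ be unramified in $F$. Put $\oo=\cO_F\otimes\Z_{(p)}$. We write $\A_f$ for the finite adeles of $F$, $\A$ for those away from $p$, and $q_w$ for the norm of a finite place $w$. Put $k=\overline{\mathbb F}_p$, and fix a complete, algebraically closed, nontrivially valued field $\kk\supset k$. Modular forms have coefficients in $\kk$.

\subsection{Spaces and manifolds}
Let $V$ be a quadratic space of even dimension $m$. It has signature $(m-\delta,\delta)$ at $\infty_1$ and is positive definite at the other real places. We take $\delta=1$ and $m\geq 6$, except where the contrary is stated. Put $n=m-1$ and $G=\SO(V)$. Let $D$ be the set of negative lines in $V_{\infty_1}$, a convex subset of projective space. For $x\in V^r$ put
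\[
Q(x)=\tfrac12\big((x_i,x_j)\big)_{i,j},\qquad D_x=\{z\in D\mid z\perp x_1,\dots,x_r\}.
\]
Let $N$ be prime to $p$ and divisible by $6\,\mathrm{disc}(F)$. Let $L\subset V$ be a lattice which is self-dual outside $N$. Let $K=\prod K_w\subset G(\A_f)$ be neat, with $K_w=\SO(L_w)$ for $w\nmid N$. Put
\[
X_K=G(F)^+\backslash D\times G(\A_f)/K,\qquad V_\oo=L\otimes\oo,\qquad \Delta=G(F)^+\cap\mathrm{Aut}(V_\oo),
\]
where $+$ refers to the identity component at $\infty_1$.

\subsection{Hecke eigensystems}
Let $\Sigma$ be a finite set of primes containing the divisors of $pN$. We write $\TT^\Sigma(G)$ and $\TT^\Sigma(\Sp_{2n})$ for the spherical Hecke algebras over $k$ away from $\Sigma$. An eigensystem $\lambda$ of $G$ has Satake parameters $s_w\in\mathrm O_m(k)$. We define $\theta(\lambda)$ to be the eigensystem of $\Sp_{2n}$ with Satake parameters
\begin{equation}\label{satake}
\chi_V(w)\cdot\big(s_w\oplus\mathrm{diag}(q_w^{m/2-1},q_w^{m/2-2},\dots,q_w^{1-m/2})\big),
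\end{equation}
where $\chi_V$ is the discriminant character.

Spinor norms of elements of $G(F)^+$ are totally positive. So for a quadratic Hecke character $\eta$, the function $\eta\circ\sn$ is locally constant on $X_K$ for small $K$. Multiplication by it replaces $s_w$ by $\eta(w)s_w$. We call $\lambda$ \emph{Eisenstein} if it is the eigensystem of some $\eta\circ\sn$, that is, if it occurs in $H^0$. We call a class \emph{odd} if the central element $-1\in G(\A_f)$ acts on it by $-1$. As $\sn(-1)=\det V$ is negative only at $\infty_1$, twisting by $\eta$ changes the parity exactly when $\eta_{\infty_1}\neq1$.

\subsection{Weil representations}
Fix a character $\psi$ of $\A$, obtained by the trace from a character over $\Q$ of conductor $\widehat\Z^p$. Put $\Sc_r=C_c^\infty(V(\A)^r,\kk)$. The Schr\"odinger model involves only roots of unity of order prime to $p$ and square roots of integers prime to $p$. Hence $G(\A)\times\Sp_{2r}(\A)$ acts on $\Sc_r$, and $b\in\Sym_r(\A)$ acts as multiplication by $\psi(\tr\,bQ(x))$.

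\subsection{Hilbert--Siegel varieties}
Let $M_r$ classify abelian schemes $A$ of dimension $r[F:\Q]$ up to prime-to-$p$ isogeny, with an $\oo$-action satisfying the determinant condition, a prime-to-$p$ polarization, and a symplectic isomorphism $\A^{2r}\cong V^pA$. The group $\Sp_{2r}(\A)$ acts on it. The quotients $M_{r,K'}$ are smooth over the Witt ring $W(k)$ with geometrically connected fibres \cite{L1}, and they are connected components of PEL Shimura varieties. By Koecher's principle, the global functions on each fibre are constant. Unless otherwise stated we work over $\kk$. Let $\omega$ be the determinant of the Hodge bundle.

Let $R_r$ be the ring of series $\sum a_Bq^B$, with $a_B\in\kk$ and $B$ in some lattice of $\Sym_r(\oo)$, such that
\[
|a_B|\exp(-\tr_{F/\Q}\tr\,BY)\to0\quad\text{for every totally positive }Y\in\Sym_r(F\otimes\R).
\]
It is the ring of functions on a tower $\HH_r$ of rigid Stein spaces. Mumford's construction (\cite[Chapter III]{FC}, \cite{L1}) gives a map $\HH_r\to M_r$ over which $\omega$ is trivialized. It is equivariant for the subgroup $J_r=\GL_r(\oo)\ltimes\Sym_r(\A)$ of the Siegel parabolic. Pull-back along this map is the $q$-expansion, which is injective on $H^0$.

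\section{Main result}
\begin{thm}\label{main}
Let $\lambda$ be the eigensystem of an odd class in $H^1(X_K,k)$, and assume that $\lambda$ is not Eisenstein. Let $\ell_0\nmid pN$ be a prime. Then there are a finite set $\Sigma\not\ni\ell_0$, a level $K'$ hyperspecial outside $\Sigma$, and $i\in\{0,1\}$, such that the character $\theta(\lambda)$ of $\TT^\Sigma(\Sp_{2n})$ occurs in $H^i(M_{n,K'},\omega^{m/2})$.
\end{thm}

The prime $\ell_0$ serves only to control the ramification of $\rho_\lambda$. We prove Theorem \ref{main} in \S\S\ref{s1}--\ref{s5}, from Lemma \ref{prim} and Propositions \ref{geod} and \ref{wt1}. We deduce Theorem \ref{galois} in \S\ref{s6}.

\section{Theta classes modulo $p$}\label{theta}
In \S\ref{alg} and \S\ref{cusp}, $m$ is any even number and $\delta\in\{0,1\}$. If $\delta=0$, then $D$ is a point.

\subsection{The algebraic class}\label{alg}
The polarization of $A$ and the form on $V$ define a symmetric quasi-isogeny $\beta$ from $A\otimes_\oo V_\oo$ to its dual, of degree prime to $p$. The members $\pi\colon Y\to M_r$ of this isogeny class correspond, by their Tate modules, to compact open subgroups of $V(\A)^{2r}$. For small subgroups, $\beta/2$ is an isogeny. We then let $\cL$ be the pull-back of the Poincar\'e bundle by $(1,\beta/2)$. These bundles are symmetric, rigidified, and compatible with pull-back. All limits below are taken as the subgroup shrinks.

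\begin{prop}\label{weil}
We have $R^i\pi_*\cL=0$ for $i\neq r\delta$. There is an isomorphism
\[
\varinjlim R^{r\delta}\pi_*\cL\otimes\omega^{m/2}\cong\Sc_r\otimes\cO_{M_r},
\]
unique up to a scalar, which is equivariant for $\Sp_{2r}(\A)$ and for the Heisenberg group of $V(\A)^{2r}$. It is equivariant for $\Delta$ up to a character.
\end{prop}
\begin{proof}
We first work over $W(k)$. The index of $\cL$ is $r\delta$, as one sees on a complex fibre. By \cite[\S16]{Mu}, only $R^{r\delta}\pi_*\cL$ is nonzero. It is locally free of rank $(\deg\beta)^{1/2}$ and commutes with base change. The theta group acts on it with weight one, so each fibre is the irreducible representation of that weight. The level structure and the symmetry of $\cL$ identify the limit of the theta groups with the adelic Heisenberg group \cite[\S4]{MNN}. Hence the limit of the $R^{r\delta}\pi_*\cL$ is $\Sc_r\otimes\cN$, for a line bundle $\cN$ defined at finite level. The Weil representation makes $\cN$ equivariant for $\Delta\times\Sp_{2r}(\A)$.

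Put $\cN'=\cN\otimes\omega^{m/2}$. Since $[2]^*\cL=\cL^4$, the class $\pi_*c_1(\cL)^{1+\dim\pi}$ is torsion. The Grothendieck--Riemann--Roch theorem then gives $c_1(\cN)=\frac12c_1(\mathrm{Lie}\,Y)=-\frac m2c_1(\omega)$ in the rational Picard group of the generic fibre. So some power $\cN'^j$ is trivial there.

A trivialization of $\cN'^j$ is unique up to a scalar. It is therefore invariant under $\Sp_{2r}(\A)$, which has no nontrivial smooth character. Pull it back to the Siegel domain and take a $j$-th root. The group $\Sp_{2r}(\oo)$ is perfect, so it fixes this root. Thus $\cN'$ is trivial over $\mathbb C$, hence on the generic fibre. As the special fibre is smooth and connected, a suitable multiple of the trivialization generates $\cN'$ over $W(k)$. The remaining assertions hold because global functions are constant.
\end{proof}

Put $\cA_r=R\Gamma(M_r,\omega^{m/2})$ and $\cB_r=\varinjlim R\Gamma(Y,\cL\otimes\omega^{m/2})$. Taking limits of Godement complexes over the finite levels, we regard both as complexes of smooth representations of $\Sp_{2r}(\A)$. The lowest cohomology group of $\cB_r$ is $\Sc_r$, in degree $r\delta$. Restriction to the zero section defines the \emph{theta class}
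\[
\Theta_r\colon\Sc_r[-r\delta]\longrightarrow\cB_r\longrightarrow\cA_r,
\]
where $\Delta$ acts trivially on $\cA_r$.

\subsection{The class at the cusp}\label{cusp}
Take the Tate module of $Y$ to be a sum of two subgroups of $V(\A)^r$. Over $\HH_r$, the variety $Y$ is then the quotient of a torus with character group $\Lambda'$ by a period lattice $\Lambda$, where $\Lambda\subset\Lambda'\subset V_\oo^r$. The bundle $\cL$ is trivial on the torus. Its sections there form the space $\widetilde R$ of convergent series $\sum_{x\in\Lambda'}b_xe_x$, where $b_x\in R_r$ and $e_x=q^{Q(x)}\zeta^x$. An element $\mu\in\Lambda$ sends $e_x$ to $e_{x+\mu}$. Put $\cB_r^\an=\varinjlim R\Gamma(\Lambda,\widetilde R)$. By Kiehl's theorem and GAGA, its cohomology is $\Sc_r\otimes R_r$, in degree $r\delta$.

We compare this with a topological model. For $x\in V^r$ put
\[
Z_x=\{(z,u)\in D\times(V\otimes_\Q\R)^r\mid z\perp x_i+u_i\text{ at $\infty_1$ for all }i\},
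\]
with no condition if $\delta=0$. This is a contractible cooriented submanifold of codimension $r\delta$. The \emph{hull} of a tuple $\sigma$ of points $(z,u)$ is the product of the convex hulls of its two projections. Consider the cochains $\kappa(\sigma,x)\in k$, with $x\in\Lambda'$, which
\begin{itemize}
\item are invariant under $(u,x)\mapsto(u-\mu,x+\mu)$ for $\mu\in\Lambda$, and
\item vanish unless the hull of $\sigma$ meets $Z_x$.
\end{itemize}
Let $\cP_r$ be the limit of these complexes, tensored with $\kk$. At each stage it is a sum, over $x\in\Lambda'/\Lambda$, of complexes computing cohomology with support in $Z_x$. By the Thom isomorphism, its cohomology is $\Sc_r$, in degree $r\delta$.

For fixed $\sigma$ and $Y$, the function $\tr_{F/\Q}\tr\,Q(x)Y$ grows quadratically on the set of $x$ with $\kappa(\sigma,x)\neq0$. Indeed, on that set it differs from a majorant by a bounded amount. So $\sigma\mapsto\sum_x\kappa(\sigma,x)e_x$ is a $\Lambda$-equivariant cochain with values in $\widetilde R$. Such cochains compute $R\Gamma(\Lambda,\widetilde R)$. We obtain a commutative diagram, equivariant for $\Delta\times J_r$:
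\begin{equation}\label{diag}
\begin{CD}
\cB_r@>>>\cB_r^\an@<<<\cP_r\\
@VVV@VVV@VVV\\
\cA_r@>>>R\Gamma(D,R_r)@=R\Gamma(D,R_r).
\end{CD}
\end{equation}
The last two vertical maps set $u=0$ and $\zeta=1$. Note that $R\Gamma(D,R_r)\simeq R_r$.

\begin{prop}\label{comp}
The scalar in Proposition \ref{weil} can be chosen so that the two maps $\Sc_r\to H^{r\delta}(\cB_r^\an)$ coincide. In particular, the character of $\Delta$ there is trivial.
\end{prop}
\begin{proof}
The map from $\cP_r$ commutes with translations and modulations, hence with the Heisenberg group. So it is multiplication by an element $a\in R_r$. It also commutes with $\Sym_r(\A)$, so $a$ is a constant. It remains to show that $a\neq0$, which is clear if $\delta=0$.

Let $\delta=1$. Fix $z\in D$ and a point of $\HH_r$ with valuation $Y$. Choose a sublattice $\Lambda^-\subset\Lambda$ of rank $r$ whose real span is close to $z^r\subset V_{\infty_1}^r$. Then $|q^{Q(x)}|\geq1$ for $x\in\Lambda^-$. Hence $\sum b_xe_x\mapsto\sum_{x\in\Lambda^-}b_x$ converges, and it is $\Lambda^-$-invariant. Apply it to the Thom class of the coset $\Lambda$, restricted to $\{z\}\times\Lambda^-_\R$. The result is the class of a point in $H^r(\Lambda^-_\R/\Lambda^-,\kk)$, which is nonzero.
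\end{proof}

We shall need the homotopies that this comparison provides, so we work in derived $\infty$-categories. The space of maps from $\Sc_r[-r\delta]$ to a complex without cohomology below degree $r\delta$ is discrete. This applies to the top row of \eqref{diag}. For $r=a+b$, it also applies to its restrictions to $M_a\times M_b$ and $\HH_a\times\HH_b$, and to tensor products of the top rows for $a$ and $b$. Thom classes are multiplicative. We therefore have the following facts, with canonical and mutually compatible homotopies.
\begin{enumerate}
\item[(C1)] The composite of $\Theta_r$ with $\cA_r\to R_r$ is the map $\Sc_r[-r\delta]\simeq\cP_r\to R_r$, equivariantly for $\Delta\times J_r$.
\item[(C2)] The restriction of $\Theta_r$ to $M_a\times M_b$ is $\Theta_a\otimes\Theta_b$, and (C1) restricts to the product of the identifications (C1) for $a$ and $b$.
\end{enumerate}
If $\delta=0$, we recover the usual theta series $\vartheta(\varphi)=\sum_x\varphi(x)q^{Q(x)}$ as the values at the origin of the sections of $\cL$. They have no common zero on $M_r$, since the square of an ample bundle has no base point. This stays true if we require $\varphi$ to be spherical at a given odd prime where $L$ is self-dual.

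\subsection{Primitives}
Now let $\delta=1$ and $r=n$. Let $C_\bullet$ be the complex spanned by the tuples of points of $D$ whose affine coordinates are algebraically independent over $F$. We regard a tuple as a geodesic simplex. This complex is a free resolution of the trivial $\Delta$-module. Put $\cY=C_\bullet\otimes_\Delta\Sc_n$.

Let $\cI$ be a resolution of $\cA_n$ by injective smooth representations, in degrees $\geq0$. By \'etale descent, $\cI^{K'}$ computes $H^*(M_{n,K'},\omega^{m/2})$ with its Hecke action. The theta class gives an $\Sp_{2n}(\A)$-equivariant chain map $\Theta\colon\cY_j\to\cI^{n-j}$. A \emph{primitive} of an $(n-1)$-cycle $y$ is an element $s\in\cI^0$ with $ds=\Theta(y)$. Thus the primitives of $0$ are the modular forms, and $\Theta(b)$ is a primitive of $\partial b$.

We call a chain \emph{nondegenerate} if its coefficients vanish at all $x\in V_\oo^n$ with $\det Q(x)=0$. Let $B_0\in\Sym_{n-1}(\oo)$. We say that a chain \emph{avoids} $B_0$ if it is a sum of terms $\sigma\otimes\varphi_1\otimes\varphi_2$, with $\varphi_1\in\Sc_{n-1}$ and $\varphi_2\in\Sc_1$, such that $\sigma\cap D_x=\emptyset$ whenever $x\in V_\oo^{n-1}$, $\varphi_1(x)\neq0$ and $Q(x)=B_0$.

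\begin{lem}\label{prim}
Let $y$ be an $(n-1)$-cycle with a primitive $s$.
\begin{enumerate}
\item If $y$ is nondegenerate, there is a series $\sum_Ba_B(y,s)q^B\in R_n$. It is linear and $J_n$-equivariant in $(y,s)$, and for $y=0$ it is the $q$-expansion of $s$.
\item If $b=\sigma\otimes\varphi$ is a nondegenerate $n$-chain, the series of $(\partial b,\Theta(b))$ is $\sum_x(\sigma\cdot D_x)\varphi(x)q^{Q(x)}$. Here $\sigma\cdot D_x$ is the intersection number.
\item If $y$ avoids $B_0$, there is a form $\mathrm{FJ}(y,s)\in H^0(M_1,\omega^{m/2})$. It is linear and $\SL_2(\A)$-equivariant in $(y,s)$. If $y$ is also nondegenerate, its $q$-expansion is $\sum_Ba_B(y,s)q^{B_{nn}}$, where $B$ runs over the matrices with upper left block $B_0$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\mathfrak B\subset\Sym_n(\oo)$, let $R_{\mathfrak B}$ be the direct summand of $R_n$ of series supported on $\mathfrak B$. For a simplex $\sigma$, consider the compact open subsets of $V(\A)^n$ which contain no $x\in V_\oo^n$ with $Q(x)\in\mathfrak B$ and $\sigma\cap D_x\neq\emptyset$. Let $\Sc_\sigma\subset\Sc_n$ and $\cP_\sigma\subset\cP_n$ consist of the elements supported on such a set. Then $\cP_\sigma\simeq\Sc_\sigma[-n]$. The spaces $\sigma\otimes\Sc_\sigma$ span a subcomplex $\cY^{\mathfrak B}$ of $\cY$.

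By (C1), the map $\cY[-n]\to R_n$ is represented on $C_\bullet\otimes_\Delta\cP_n$ by
\begin{equation}\label{pair}
\sigma\otimes\kappa\longmapsto\sum_x\kappa(\sigma\times0,x)\,q^{Q(x)}.
\end{equation}
Its component in $R_{\mathfrak B}$ vanishes identically on the spaces $\sigma\otimes\cP_\sigma$. This gives a null-homotopy of $\cY^{\mathfrak B}[-n]\to R_{\mathfrak B}$. It is compatible with $J_n$ and with shrinking $\mathfrak B$. For a cycle $y\in\cY^{\mathfrak B}_{n-1}$, a primitive gives a second null-homotopy of the image of $y$. The difference of the two is an element of $R_{\mathfrak B}$.

If $\det Q(x)\neq0$, then $D_x$ is empty or a rational point, so it misses all our simplices of dimension less than $n$. Hence for nondegenerate $y$ we may take $\mathfrak B=\Sym_n(\oo)$. This proves (1). For the same reason, only the $n$-simplex contributes to \eqref{pair} in the situation of (2). It contributes the value of the Thom class. This proves (2).

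For (3), restrict to $M_{n-1}\times M_1$ and expand the first factor at the cusp. By (C1) and (C2), $\Theta_n$ becomes the product map $\cP_{n-1}\otimes\Sc_1[-1]\to R_{n-1}\otimes\cA_1$. Apply the construction above to the first factor, with $\mathfrak B=\{B_0\}$. We get a null-homotopy of the coefficient of $q^{B_0}$ on the chains avoiding $B_0$. It is $\SL_2(\A)$-equivariant, because that group acts only on the second factor. Comparing it with $s$, we obtain $\mathrm{FJ}(y,s)\in H^0(\cA_1)$.

Now expand the second factor as well. The cup product $\cP_{n-1}\otimes\cP_1\to\cP_n$ respects supports in $x$. So by (C2), our null-homotopy becomes the one attached to the set of all $B$ with upper left block $B_0$. This gives the formula for the $q$-expansion.
\end{proof}

\section{Special geodesics}
In this section $V$ has any dimension $m\geq3$, and $\delta=1$. Put $P=p\ell_0$. Let $v$ be a place with $F_v=\Q_\ell$, where $\ell>m$ and $\ell\nmid P$. Let $\g$ be the set of elements of $\mathrm{Lie}\,G(F_v)$ which preserve a given lattice in a space containing $V_v$. Put
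\[
K(r)=\exp(\ell^r\g),\qquad\Gamma(r)=G(F)^+\cap K^vK(r)\qquad(r\geq1),
\]
where $K^v$ is neat and is the stabilizer of a self-dual lattice at $P$. By strong approximation, the closure of $\Gamma(r)$ at the places above $P$ and at $v$ contains the product of $K(r)$ with the image of the integral spin group.

We call $\ep\in\Gamma(r)$ \emph{special} if
\begin{itemize}
\item it fixes pointwise a totally positive subspace $U$ of dimension $m-2$, and
\item its eigenvalues $\alpha^{\pm1}$ on $U^\perp$ are such that $\alpha^2-1$ is prime to $P$.
\end{itemize}
We then put $T_\ep=\SO(U^\perp)$. For $\Xi\in\g^*=\Hom(\g,\Z_\ell)$ and $r\geq2b$, define a character $\xi$ of $K(r-b)/K(r)$ by $\xi(\exp\ell^{r-b}Z)=\zeta_{\ell^b}^{\Xi(Z)}$, where $\zeta_{\ell^b}\in k$ has order $\ell^b$.

\begin{prop}\label{geod}
Let $\mathcal C\subset\g^*\setminus\{0\}$ be compact. Let $b$ be large, and then let $r$ be large. Let $\Xi\in\mathcal C$, and let $c\neq0$ be an element of $\Hom(\Gamma(r),k)$ on which $\Gamma(r-b)$ acts by $\xi$. Then $c(\ep)\neq0$ for some special $\ep$ such that $\xi$ is nontrivial on $T_\ep(F_v)\cap K(r-b)$.
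\end{prop}
\begin{proof}
Suppose that $c$ vanishes on all such $\ep$. We show that $c=0$ by induction on $m$.

Let $m=3$. Every nontrivial element of the cocompact Fuchsian group $\Gamma(r)$ fixes a totally positive line. Let $\overline\Gamma$ be the closure of $\Gamma(r)$ at $P$ and $v$. Consider the elements of $\overline\Gamma$ which satisfy the eigenvalue condition at $P$ and whose $v$-component is $\exp\ell^rZ$ with $\Xi(Z)\not\equiv0\bmod\ell^b$. They form a nonempty open set, and $c$ vanishes on its intersection with $\Gamma(r)$. So $c$ extends continuously to $\overline\Gamma$. But $\overline\Gamma$ has no quotient of order $p$, since $\ell\neq p$ and $\SL_2(\cO_w)$ is perfect for $w\mid P$. Thus $c=0$.

Let $m\geq4$. Call $x\in V$ admissible if it is integral at $P$ and $Q(x)$ is totally positive and prime to $P$. The induction hypothesis applies to $x^\perp$. We denote stabilizers by subscripts. By compactness we may assume that $\mathcal C=\Xi_0+\ell^s\g^*$, and that there is an admissible $x$ such that no element of $\mathcal C$ vanishes on $\g_x$. The group $\Gamma(s)$ preserves $\mathcal C$. Fix a finite set of generators $\gamma$ of $\Gamma(s)$.

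For each $\gamma$ and each $\Xi'\in\mathcal C$, there is an admissible $y$ such that
\begin{itemize}
\item the planes $\langle x,y\rangle$ and $\langle\gamma x,y\rangle$ are totally positive, and
\item $\Xi'$ is nonzero on both $\g_{x,y}$ and $\g_{\gamma x,y}$.
\end{itemize}
Indeed, the first condition holds if $y$ is close at $\infty_1$ to a positive vector orthogonal to $x$ and $\gamma x$. The second holds on a dense open subset of $V_v$, since the $\g_{x,y}$ span $\g_x\otimes\Q$. So weak approximation applies. By compactness, finitely many $y$ suffice.

The closure of $\Gamma(1)_{x,y}$ in $G_{x,y}(F_v)$ is open. For $m\geq5$ this is strong approximation. For $m=4$ it holds because $\Gamma(1)_{x,y}$ is infinite and $G_{x,y}(\Q_\ell)$ has dimension one. The same is true with $\gamma x$ in place of $x$. So for large $b$ and $r$, the character attached to $\Xi'$ is nontrivial on $\Gamma(r-b)_{x,y}$ and on $\Gamma(r-b)_{\gamma x,y}$. We also take $b$ and $r$ large enough for the induction hypothesis to apply to $x$ and to the finitely many $y$.

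Let $W$ be the span of the $\Gamma(s)$-conjugates of $c$. Each conjugate $c'$ satisfies our assumption with some $\Xi'\in\mathcal C$. By induction, it vanishes on $\Gamma(r)_x$, and on $\Gamma(r)_y$ for the vectors $y$ attached to $\Xi'$. The index $[\Gamma(s):\Gamma(r)]$ is a power of $\ell$. Hence the evaluation map $\Gamma(r)\to W^*$ extends to a cocycle $z\colon\Gamma(s)\to W^*$, and we may normalize $z$ to vanish on $\Gamma(s)_x$.

Evaluation at $c'$ turns $z$ into an affine action of $\Gamma(r-b)$ on a line. The group $\Gamma(r-b)_x$ fixes $0$, and $\Gamma(r-b)_{\gamma x}$ fixes $z(\gamma)(c')$. The group $\Gamma(r-b)_y$ acts through an $\ell$-group, so it has a fixed point too. It shares with each of the other two groups an element with nontrivial linear part. Such an element has only one fixed point, so the three points coincide. Thus $z(\gamma)(c')=0$ for all $\gamma$ and $c'$. It follows that $z=0$, and so $c=0$.
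\end{proof}

\section{Dihedral forms of weight one}
Let $E/F$ be a quadratic extension unramified above $p$. Let $\Omega$ be a finite set of finite places prime to $p$. Let $\q\notin\Omega$ be a place split in $E$ with $q_\q\equiv1\bmod p$, and let $\varpi$ be a uniformizer of $F_\q$. Let $I\subset\SL_2(F_\q)$ be the pro-unipotent Iwahori subgroup. For nonzero $t\in\cO_\q$ put $U_t=[I\,\mathrm{diag}(t,t^{-1})\,I]$. These operators are invertible, and they extend to an action of $F_\q^\times$ on $I$-invariants.

Let $\alpha\in E$ be a unit of relative norm $1$, whose order modulo every prime above $\Omega$ is prime to $p$. We embed $E$ in $F_\q$. Note that the condition on $\alpha$ persists if we add to $\Omega$ a place $w$ with $q_w\not\equiv\pm1\bmod p$.

\begin{prop}\label{wt1}
Let $g\in H^0(M_1,\omega)$ be invariant under $I$, and under $\SL_2(\cO_w)$ for $w\notin\Omega\cup\{\q\}$. Assume that for almost all $w$ inert in $E$, the $q$-expansions of all $\SL_2(F_w)$-translates of $g$ involve only exponents $\nu\neq0$ with $\mathrm{ord}_w\nu$ even. Put $g'=(U_\alpha-1)g$. If $U_\alpha g'=g'$ and $U_\varpi g'=\zeta g'$ with $\zeta\neq\pm1$, then $g'=0$.
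\end{prop}
\begin{proof}
The variety $M_{1,K'}$ covers a component of a Shimura variety for $\GL_2$. The covering group is a $2$-group of totally positive units modulo squares. By Chevalley's theorem on units, $g$ descends to such a component after we raise the level at finitely many auxiliary places. These are subject only to conditions in a $2$-power Kummer extension, which is unramified above $p$. So we may choose them with $q_w\not\equiv\pm1\bmod p$, and we add them to $\Omega$. We extend $g$ by zero to the other components.

Let $w$ be one of the inert places in the assumption. A translate of $T_wg$ lies in the $\SL_2(F_w)$-module generated by $g$ and is fixed by the nonstandard maximal compact subgroup. Its exponents have valuation at least $1$, hence at least $2$. So it is fixed by a larger unipotent group, and therefore by all of $\SL_2(F_w)$. Its $q$-expansion is then constant, hence zero. Thus $T_wg=0$.

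Let $\TT$ be the finite algebra generated by the $U_t$ and the unramified Hecke operators on the module generated by $g$. Suppose that $g'\neq0$. Choose a maximal ideal $\mathfrak m$ at which $g'$ has a nonzero component. Then $U_\varpi\equiv\zeta\bmod\mathfrak m$. The trace of the pseudo-representation in Theorem \ref{ddw} vanishes outside $\Gal(\overline F/E)$. So the residual representation is induced from a character $\overline\chi$ of $\Gal(\overline F/E)$. By \eqref{lg}, $\overline\chi$ differs from its conjugate, and the residual representation is irreducible.

Theorem \ref{ddw} now gives a representation $\rho$ over $\TT_{\mathfrak m}$ which is unramified outside $\Omega\cup\{\q\}$, in particular above $p$. It has the same trace as its twist by the character of $E/F$, so it is isomorphic to that twist. Hence it is induced from a character $\chi$ with values in $\TT_{\mathfrak m}^\times$. Let $\chi^-$ be the quotient of $\chi$ by its conjugate, regarded as an idele class character of $E$. By \eqref{lg},
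\[
\chi^-(t)+\chi^-(t)^{-1}=U_t+U_t^{-1}\qquad(t\in F_\q^\times).
\]
Since $\zeta\neq\zeta^{-1}$, it follows that $\chi^-(t)=U_t^{\pm1}$, with a sign independent of $t$.

Evaluate $\chi^-$ on the principal idele $\alpha^2$. The places above $\Omega$ contribute an element of order prime to $p$. The two places above $\q$ contribute $U_\alpha^{\pm4}$. All other places contribute $1$. So $U_\alpha$ has order prime to $p$ in $\TT_{\mathfrak m}$. As $(U_\alpha-1)^2g=0$, the $\mathfrak m$-component of $(U_\alpha-1)g$ vanishes. This is a contradiction.
\end{proof}

\section{Proof of main theorems}
In \S\S\ref{s1}--\ref{s5} we assume that the conclusion of Theorem \ref{main} fails.

\subsection{Choice of a geodesic}\label{s1}
Let $c$ be an odd eigenclass for $\lambda$. Let $K''\subset K$ be a normal open subgroup which differs from $K$ only at $N$. The kernel of the pull-back to $X_{K''}$ is $H^1(K/K'',H^0(X_{K''},k))$, and all its eigensystems are Eisenstein. So $c$ survives at every such level. We may therefore assume that $K_w$ has pro-order prime to $p$ for $w\mid N$.

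Choose a place $v$ with $F_v=\Q_\ell$, where $\ell>m$, $\ell\nmid pN\ell_0$ and $\ell\not\equiv1\bmod p$.

\begin{lem}
The $G(F_v)$-module generated by $c$ in $\varinjlim_rH^1(X_{K^vK(r)},k)$ is infinite-dimensional.
\end{lem}
\begin{proof}
Otherwise $\Spin(V_v)$ fixes $c$. Consider, on a connected component, the problem of extending $c$ to the $v$-arithmetic congruence subgroup of $\Spin(V)$. The obstruction lies in the continuous cohomology group $H^2(\Spin(V_v),k)=\Hom(\mu(\Q_\ell),k)$, which is zero. This $v$-arithmetic group has rank at least $2$, and $m\geq5$. So its congruence kernel has order at most $2$; see \cite{Kn} and the survey \cite{PR}. Hence $c$ vanishes on a congruence subgroup of each component. As $\Spin(L_w)$ is perfect for $w\nmid N$, it already vanishes at a level $K''$ as above. This is a contradiction.
\end{proof}

The module in the lemma is admissible. So for arbitrarily large $r$, it contains a nonzero vector fixed by $K(r)$ whose $K(r-1)$-average is zero. We decompose this vector under $K(r-b)/K(r)$. We then apply Proposition \ref{geod} to the finitely many connected components, with $\mathcal C=\g^*\setminus\ell\g^*$. After conjugating $K$ and $L$ away from $P$ and $v$, and renaming, we have the following data:
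\begin{itemize}
\item an odd class $c\in H^1(X_{K^vK(r)},k)$ with eigensystem $\lambda$ away from $v$, which is an eigenvector of $K_v^\circ=K(r-b)$;
\item a special element $\ep\in\Gamma(r)$ with $c(\ep)\neq0$, such that the eigencharacter is nontrivial on $T(F_v)\cap K_v^\circ$, where $T=T_\ep$.
\end{itemize}
Write $V=U\oplus U'$, where $U$ is the fixed space of $\ep$. Then $T=\SO(U')$ is the norm one torus of the quadratic extension $E=F(\alpha)$. Let $\Omega$ consist of $v$ and the places dividing $N(\alpha^2-1)$. It is prime to $P$, and $\alpha$ has order prime to $p$ modulo each prime above $\Omega$. Outside $\Omega$, the extension $E/F$ is unramified and $L$ is a sum of self-dual lattices in $U$ and $U'$.

Fix a basis $x^0$ of $U$ which generates $L\cap U$ at $P$, and put $B_0=Q(x^0)$. For $t\in T(\A_f)$ and $z\in D_{x^0}$, the segment from $(z,t)$ to $(\ep z,t)$ is a loop. Let $f(t)$ be the value of $c$ on it. Then $f$ is a function on the finite group
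\[
T(F)^+\backslash T(\A_f)/(T(\A_f)\cap K^vK(r)),
\]
and $f(1)\neq0$. The element $(-1_U,1_{U'})\in G(F)^+$ fixes $D_{x^0}$ pointwise. Since $c$ is odd, it follows that
\begin{equation}\label{odd}
f(-t)=-f(t),
\end{equation}
where $-t$ is the product of $t$ with $-1_{U'}$.

\subsection{An auxiliary prime}
There are infinitely many places $\q$, split in $E$, such that
\begin{enumerate}
\item[(a)] $q_\q\equiv1\bmod p$, and the order of $\alpha$ modulo $\q$ is divisible by $p$;
\item[(b)] $f(\varpi t)=\zeta f(t)$ for all $t$, where $\varpi\in F_\q^\times=T(F_\q)$ and $\zeta\neq1$ has $\ell$-power order.
\end{enumerate}
Indeed, (b) holds if $\varpi$ has the same class as a suitable element of $T(F_v)\cap K_v^\circ$. By Hilbert's Theorem 90, this prescribes a Frobenius element in an abelian extension $H/E$ unramified above $p$. Write $\alpha=\alpha_1^{p^j}$, where $\alpha_1$ is not a $p$-th power in $E$. Then (a) holds if $\q$ splits in $E(\mu_{p^{j+1}})$ and $\alpha_1$ is not a $p$-th power modulo $\q$. We have $H\cap E(\mu_{p^{j+1}})=E$. Also $\alpha_1^{1/p}$ lies in no abelian extension of $E$, because $\mu_p\not\subset E$. So Chebotarev's theorem applies.

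Fix such a $\q$ of large norm. Let $K_1\subset G(\A^v)$ be obtained from $K$ by passing to the principal congruence subgroup at $\q$. Put
\[
\Delta^\circ=\Delta\cap K_v^\circ,\qquad X_1=\Delta^\circ\backslash D\times G(\A^v)/K_1,\qquad K_T=T(\A^v)\cap K_1 .
\]
The class $c$ defines a class on $X_1$ with coefficients in a local system of rank one. We denote the corresponding character of $K_v^\circ$ by $\xi$.

By Witt's theorem and weak approximation for $T$, the group $\Delta^\circ$ is transitive on the set of $x\in V_\oo^{n-1}$ with $Q(x)=B_0$ and $x_v\in K_v^\circ x^0$. Hence the pairs $(D_x,g)$, with such $x$ and with $g^{-1}x\in K_1x^0$ away from $v$, make up the image in $X_1$ of
\[
Z=\Delta_T^\circ\backslash D_{x^0}\times T(\A^v)/K_T,\qquad\Delta_T^\circ=\Delta^\circ\cap T(F).
\]
This finite union of circles is embedded. To see this, suppose that $(D_x,g)$ meets $(D_{x'},g)$. Then all conjugates of $Q(x_i-x_i')$ lie between $0$ and a bound independent of $\q$. This number lies in $\q^2$ times a fixed fractional ideal. So it is zero, and $x=x'$.

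The restriction of $c$ to $Z$ is zero. Indeed, $T(F)\cap\Gamma(r)$ is infinite cyclic, and $\ep$ generates a subgroup of index prime to $p$. So by (a), every element of this cyclic group which is trivial modulo $\q$ is a $p$-th power in it.

Therefore the Poincar\'e dual of $c$ on $X_1$ is represented by a cycle
\[
\widetilde c=\sum_i\sigma_i\otimes a_ig_i\in C_{n-1}\otimes_{\Delta^\circ}\big(\xi\otimes k[G(\A^v)/K_1]\big)
\]
all of whose simplices are disjoint from $Z$.

\subsection{Canonical primitives}
Let $\Sc^\circ\subset\Sc_n$ consist of the functions on which $K_v^\circ$ acts by $\xi$, which are supported where $\det Q(x_v)\neq0$, and which are fixed by $K'_{\ell_0}=\Sp_{2n}(\cO_F\otimes\Z_{\ell_0})$. Put $\cY^\circ=C_\bullet\otimes_{\Delta^\circ}\Sc^\circ$. This complex maps to the nondegenerate chains of $\cY$.

\begin{lem}\label{zero}
If $b$ is an $n$-cycle of $\cY^\circ$, then $\Theta(b)=0$.
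\end{lem}
\begin{proof}
Let $x\in V_\oo^n$ with $Q(x)$ totally positive. Its stabilizer in $G$ is trivial. The map $\varphi\mapsto(g\mapsto\varphi(gx))$ takes $b$ to an $n$-cycle with coefficients in $\xi$ on $\Delta^\circ\backslash D\times G(\A^v)/K''$, for some $K''$. By strong approximation, $\xi$ is nontrivial on every component of this $n$-manifold. So the cycle has multiplicity zero at every point. By Lemma \ref{prim} (2), the Fourier coefficients of $\Theta(b)$ are sums of such multiplicities.
\end{proof}

Let $\mathcal F\subset\Sc^\circ$ consist of the $K_1$-invariant functions whose component at $\ell_0$ is the characteristic function of $L^n$. For $\varphi\in\mathcal F$ put
\[
y(\varphi)=\sum_i\sigma_i\otimes a_ig_i\varphi .
\]
This is an $(n-1)$-cycle of $\cY^\circ$. Let $\mathcal E$ be the space of pairs $(y,s)$, consisting of an $(n-1)$-cycle of $\cY^\circ$ and a $K'_{\ell_0}$-invariant primitive, modulo the pairs $(\partial b,\Theta(b))$. By Lemma \ref{zero}, the $K'_{\ell_0}$-invariant modular forms inject into $\mathcal E$.

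\begin{lem}
The cycle $y(\varphi)$ has a unique primitive $s(\varphi)$ with the following property. For some $\Sigma\not\ni\ell_0$, it is unramified outside $\Sigma$, and $\TT^\Sigma(\Sp_{2n})$ acts on $(y(\varphi),s(\varphi))\in\mathcal E$ by $\theta(\lambda)$.
\end{lem}
\begin{proof}
Choose $\Sigma\not\ni\ell_0$ outside which all data are unramified, and a neat $K'$, hyperspecial outside $\Sigma$, which fixes $\varphi$. Let $\tau\in\TT^\Sigma(\Sp_{2n})$. By Theorem \ref{rallis}, $\tau y(\varphi)-\theta(\lambda)(\tau)y(\varphi)$ is the boundary of a $K'$-invariant chain. So $\TT^\Sigma(\Sp_{2n})$ acts by $\theta(\lambda)$ on the class of $\Theta(y(\varphi))$ in $H^1(M_{n,K'},\omega^{m/2})$. By our assumption this class is zero, and there is a $K'$-invariant primitive $s$.

The pair $(y(\varphi),s)$ is an eigenvector modulo the finite-dimensional space $H^0(M_{n,K'},\omega^{m/2})$, in which $\theta(\lambda)$ does not occur. So it becomes an eigenvector after we add a modular form to $s$. Two solutions differ by a modular form on which the Hecke algebra acts by $\theta(\lambda)$, so they are equal.
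\end{proof}

By uniqueness, $s(\varphi)$ is linear in $\varphi$. It is equivariant for $\Sp_{2n}$ at all places away from $v$ and $\ell_0$, and for the Siegel parabolic at $v$. Put $a_B(\varphi)=a_B(y(\varphi),s(\varphi))$. We apply Lemma \ref{prim} (1) to $\Sym_n(\A)$. It shows that $a_B$ vanishes unless $B$ is integral at $P$. It also shows that $a_B(\varphi)$ depends only on the restriction of $\varphi$ to the locus where $Q(x)=B$ away from $\ell_0$.

\subsection{Forms of weight one}
Let $\varphi_U$ and $\varphi'$ be Schwartz functions on $U(\A)$ and $U'(\A)$, both spherical at $\ell_0$. Assume that $\varphi'$ is $K_T$-invariant, that $T(F_v)\cap K_v^\circ$ acts on it by $\xi$, and that it is supported on anisotropic vectors at $v$.

The set $K_1K_v^\circ x^0$ is compact and open in the adelic quadric $Q=B_0$. By extending functions constantly in a direction transverse to this quadric, we find $\varphi\in\mathcal F$ such that
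\begin{itemize}
\item $\varphi(x^0,\cdot)=\varphi_U\otimes\varphi'$, and
\item $\varphi$ is supported in $\mathcal U\times V(\A)$, where $\mathcal U$ is a compact open set which meets the quadric in $K_1K_v^\circ x^0$.
\end{itemize}
Since $\widetilde c$ misses $Z$, the cycle $y(\varphi)$ avoids $B_0$.

A matrix $B$ which is integral at $P$ and has upper left block $B_0$ is uniquely of the form $Q(x^0,u)+\mathrm{diag}(0,\nu)$, with $u\in U$ and $\nu\in F$ integral at $P$. On the support of $\varphi$, the locus $Q=B$ consists of the $K_1K_v^\circ$-translates of the vectors $(x^0,u+u')$ with $u'\in U'(\A)$ and $Q(u')=\nu$. Hence
\[
a_B(\varphi)=\varphi_U(u)\,b_{u,\nu}(\varphi'),
\]
where $b_{u,\nu}(\varphi')$ depends only on the restriction of $\varphi'$ to the locus $Q(u')=\nu$ away from $\ell_0$. Equivariance under the unipotent elements of $\GL_n(\oo)$ which translate $u$ shows that $b_{u,\nu}=b_{0,\nu}$.

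Put $\Phi(\varphi')=\sum_\nu b_{0,\nu}(\varphi')q^\nu$. By Lemma \ref{prim} (3),
\[
\mathrm{FJ}(y(\varphi),s(\varphi))=\vartheta(\varphi_U)\,\Phi(\varphi').
\]
The forms $\vartheta(\varphi_U)$ have weight $m/2-1$ and no common zero. Therefore $\Phi(\varphi')\in H^0(M_1,\omega)$. This form is spherical at $\ell_0$, and $\Phi$ is $\SL_2$-equivariant away from $v$ and $\ell_0$.

Let $\ep_\q\in T(F_\q)$ be the component of $\ep$ at $\q$. Let $\mathrm{sgn}(u')=\pm1$ distinguish the two components of the positive cone of $U'_{\infty_1}$.

\begin{lem}\label{hecke}
Up to a sign independent of $\varphi'$, we have
\[
\Phi(\ep_\q\varphi')-\Phi(\varphi')=\sum_{(u',t)}\mathrm{sgn}(u')\,\varphi'(t^{-1}u')\,f(t)\,q^{Q(u')}.
\]
Here $u'\in U'\cap V_\oo$ has totally positive norm, $t\in T(\A^v)/K_T$, and the pairs are taken modulo $\Delta_T^\circ$.
\end{lem}
\begin{proof}
Let $c_0$ be a cycle dual to $c$ which is pulled back from the level prime to $\q$, and write $\widetilde c=c_0+\partial b_0$. Right translation by $\ep_\q$ acts on $X_1$ and fixes $c_0$. So the chain $b=b_0\ep_\q-b_0$ has boundary $\widetilde c\,\ep_\q-\widetilde c$. Form $b(\varphi)\in\cY^\circ_n$ from $b$ as we formed $y(\varphi)$ from $\widetilde c$. Then $y(\ep_\q\varphi-\varphi)=\partial b(\varphi)$. By uniqueness, $s(\ep_\q\varphi-\varphi)=\Theta(b(\varphi))$.

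Since $\ep_\q$ fixes $x^0$, the function $\ep_\q\varphi$ is a permissible extension of $\varphi_U\otimes\ep_\q\varphi'$. Lemma \ref{prim} (2) now gives the stated formula, with $f(t)$ replaced by the multiplicity of $b$ at the point $(D_{(x^0,u')},t)$ of $Z$.

The element $\ep$ lies in $K_1$ away from $\q$, and $\xi(\ep)=1$. So translation by $\ep_\q$ moves each point of $Z$ along its circle by $\ep^{-1}$. The multiplicity of $b$ is the change in the multiplicity of $b_0$ along this segment. Since $\widetilde c$ misses $Z$, this change is the intersection number of the segment with $c_0$. Up to a fixed sign, that number is $f(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s5}
Identify $U'$ with $E$, equipped with a multiple of the norm form. Every narrow ideal class of $E$ contains primes of degree one with norm $\not\equiv\pm1\bmod p$, since $p\geq5$ is unramified in $E$. We add the place below one such prime to $\Omega$. Then there is $u_0\in U'$ with $Q(u_0)$ totally positive, such that $u_0\in L_w$ and $Q(u_0)$ is a unit for all finite $w\notin\Omega$. We choose $\varphi'=\bigotimes\varphi'_w$ as follows.
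\begin{itemize}
\item For $w\notin\Omega\cup\{\q\}$, it is the characteristic function of $L_w\cap U'_w$.
\item For $w\in\Omega$, it has the invariance and support properties required above, and $\varphi'_w(u_0)=1$. Its support meets $T(F_w)u_0$ only in the orbit of $u_0$ under $T(F_w)\cap K_w$, with $K_v^\circ$ in place of $K_w$ if $w=v$.
\item At $\q$, choose integral coordinates with $Q(a,b)=ab$ and $u_0=(1,*)$. Let $\varphi'_\q$ be the characteristic function of $(1+\q)\times\cO_\q$.
\end{itemize}
A partial Fourier transform in $b$ linearizes the action of $\SL_2(F_\q)$ and shows that $\varphi'_\q$ is $I$-invariant. For nonzero $t\in\cO_\q$ we have
\[
(U_t\varphi'_\q)(a,b)=|t|^{-1}\,\mathbf 1_{\cO_\q}(ab)\,\varphi'_\q(ta,tb)=\varphi'_\q(ta,t^{-1}b),
\]
because $|t|=1$ in $k$. So the $U_t$ act on $\varphi'$ and its translates as the elements of $T(F_\q)$ do. We choose the embedding $E\to F_\q$ so that $U_\alpha$ acts as $\ep_\q$.

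Put $g=\Phi(\varphi')$. It has the level required in Proposition \ref{wt1}. The exponents of $g$ and of its translates at a place $w\nmid v\ell_0$ are nonzero and are represented by $U'_w$. This gives the condition at almost all inert places. The form $g'=(U_\alpha-1)g$ is computed by Lemma \ref{hecke}. Since $f$ is invariant under $T(\cO_\q)$ and satisfies (b), we have $U_\alpha g'=g'$ and $U_\varpi g'=\zeta^{\pm1}g'$. As $\zeta\neq\pm1$, Proposition \ref{wt1} gives $g'=0$.

On the other hand, consider the coefficient of $q^{Q(u_0)}$ in Lemma \ref{hecke}. By the choice of $\varphi'$, exactly two classes of pairs $(u',t)$ contribute, one for each value of $\mathrm{sgn}(u')$. Their sum is $\pm(f(1)-f(-1))$. By \eqref{odd}, this equals $\pm2f(1)\neq0$. This contradiction proves Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{galois}}\label{s6}
Let $S=\bigoplus_{|i|<m/2}\chi_p^i$, where $\chi_p$ is the mod $p$ cyclotomic character. If $\lambda$ is the eigensystem of $\eta\circ\sn$, we take $\rho_\lambda=\eta\otimes(S\oplus\chi_V)$.

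Otherwise, fix $\ell_0\nmid pN$. We may assume that the eigenclass is odd. If necessary, we achieve this by a twist with a quadratic character which is nontrivial at $\infty_1$ and unramified above $p\ell_0$, and we undo the twist at the end. Theorem \ref{main} and Proposition \ref{coh} give a semisimple representation $R$ of dimension $2m-1$. At almost all places, including those above $\ell_0$, it is unramified and its Frobenius elements have the eigenvalues \eqref{satake}.

We must remove $\chi_VS$ from $R$. Choose a quadratic character $\eta\neq1$ which is trivial at $\infty_1$ and unramified above $p$. The same construction for the twist of $\lambda$ by $\eta$ gives a representation $R'$. By the Chebotarev and Brauer--Nesbitt theorems,
\[
R'\oplus\eta\chi_VS\cong\eta R\oplus\chi_VS .
\]
Every nontrivial power of $\chi_p$ is ramified above $p$. So $\eta\chi_VS$ and $\chi_VS$ have no common constituent, and $R=\chi_V(\rho_\lambda\oplus S)$ for some $\rho_\lambda$ of dimension $m$. It has the required property at almost all places, including those above $\ell_0$. By Chebotarev's theorem it does not depend on $\ell_0$. This completes the proof. \qed

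\appendix
\section{Results on Hecke algebras}
\subsection{The unramified theta correspondence}
\begin{thm}[Howe \cite{Ho}, Rallis \cite{Ra}]\label{rallis}
Let $w\nmid pN$, and let $\varphi_w$ be the characteristic function of $L_w^n$. Let $\tau\mapsto\tau^\flat$ be the homomorphism from the spherical Hecke algebra of $\Sp_{2n}(F_w)$ to that of $G(F_w)$ which is dual to \eqref{satake}. Then $\tau\varphi_w=\tau^\flat\varphi_w$.
\end{thm}
For both groups the Satake isomorphism is defined over $\Z[1/q_w]$, so the identity holds over $k$. The elements $\tau$ and $\tau^\flat$ are invariant under $g\mapsto g^{-1}$. Hence Poincar\'e and Serre duality do not change their eigenvalues.

\subsection{Coherent cohomology}
\begin{prop}\label{coh}
Let $i\leq1$, and let $K'$ be neat and hyperspecial outside $\Sigma$. Then $H^i(M_{n,K'},\omega^{m/2})$ is finite-dimensional. For every eigensystem of $\TT^\Sigma(\Sp_{2n})$ in it, there is a semisimple representation $\Gal(\overline F/F)\to\GL_{2n+1}(k)$, unramified outside $\Sigma$, whose Frobenius eigenvalues are those of the Satake parameters.
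\end{prop}
\begin{proof}
We combine three known theorems.
\begin{itemize}
\item Lan \cite{L2}: in degrees less than the codimension of the minimal boundary minus one, the coherent cohomology of a PEL variety with good reduction equals that of the canonical extension on a toroidal compactification. Here the codimension is $n[F:\Q]$.
\item Boxer \cite{Bo} (see also \cite{GK}): the mod $p$ cohomology of a subcanonical extension is, in every degree, a Hecke subquotient of the integral cusp forms of the same weight twisted by an arbitrarily large power of $\omega$. By Serre duality, this applies to our eigensystems.
\item Scholze \cite[Theorem 5.1.4]{Sch}, based on \cite{Ar}: a holomorphic cuspidal eigenform on $\Sp_{2n}$ over $F$ of large parallel weight has a $p$-adic Galois representation of dimension $2n+1$. This representation is unramified and matches the Satake parameter at every unramified place not above $p$.
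\end{itemize}
We take the semisimplified reduction of this representation.
\end{proof}

\subsection{Hilbert modular forms of weight one}
\begin{thm}[Deo--Dimitrov--Wiese \cite{DDW}]\label{ddw}
Let $p\geq5$ be unramified in $F$. Let $\TT$ be the algebra generated by the operators $T_w$ and $\langle w\rangle$, for $w\nmid p\mathfrak n$, on the mod $p$ Hilbert modular forms of parallel weight one and level $\mathfrak n$ prime to $p$. There is a two-dimensional pseudo-representation of $\Gal(\overline F/F)$ over $\TT$, with trace $T_w$ and determinant $\langle w\rangle$ at $\Frob_w$. If it is residually irreducible at $\mathfrak m$, it comes from a representation over $\TT_{\mathfrak m}$ which is unramified at all finite places prime to $\mathfrak n$, including those above $p$.
\end{thm}

We use two supplements. First, the theorem is stated in \cite{DDW} for $\Gamma_1(\mathfrak n)$, but it follows for every level with the same prime divisors. Given a form and one of its Fourier coefficients, we can use unipotent and diagonal matrices at those primes to move the index of the coefficient to $1$ there, and to discard all indices not close to $1$. The translates of the result by $\mathrm{diag}(a,1)$, for units $a$ in distinct residue classes, have disjoint supports. Their sum has level $\Gamma_1(\mathfrak n')$ for some $\mathfrak n'$. So a Hecke operator which kills all the forms of these levels kills the given form.

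Second, suppose that the level at $\q$ is the pro-unipotent Iwahori subgroup and that $q_\q\equiv1\bmod p$. If an element $\sigma$ of the Weil group of $F_\q$ maps to $t\in F_\q^\times$, then
\begin{equation}\label{lg}
\frac{\tr(\sigma)^2}{\det(\sigma)}-2=U_t+U_t^{-1}.
\end{equation}
In characteristic $0$ and large weight, this identity with $|t|U_t$ in place of $U_t$ is local-global compatibility at $\q$ \cite{Ca,Ta}. Its right side is central in the Iwahori--Hecke algebra, so it holds on the whole space of forms. We pass to weight one by multiplying with a large power of the Hasse invariant and lifting to characteristic $0$.

\end{document}
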